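\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cU}{\mathcal U}
\newcommand{\cB}{\mathcal B}
\newcommand{\sA}{\mathsf A}
\newcommand{\sR}{\mathsf R}
\newcommand{\sB}{\mathsf B}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}

\begin{document}

\title{One positive solution generates infinitely many sign-changing solutions in fractional pure critical exponent problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the problem
\[
(-\Delta)^su=|u|^{2^\star_s-2}u,\qquad u\in D^s_0(\Omega),\qquad 0<s\le1,
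\]
in a smooth bounded domain without symmetries. For $s>\frac12$ we prove that one positive solution forces the existence of infinitely many sign-changing solutions of unbounded energy, provided that it is nondegenerate or is detected by the homology of the sublevel sets. The domain is arbitrary, and it may be contractible. For every $s\in(0,1]$ we also prove that there are infinitely many solutions whenever $\Omega$ has nontrivial homology. For an open and dense set of such domains, these solutions change sign. The proofs rely on a finite-dimensional reduction which is uniform in the number and in the arrangement of the bubbles.
\end{abstract}

\section{Introduction}

This paper is about the number of solutions of
\begin{equation}\label{P}
(-\Delta)^su=|u|^{2^\star_s-2}u,\qquad u\in D^s_0(\Omega),\qquad 2^\star_s:=\frac{2N}{N-2s}.
\end{equation}
Here $N\ge2$, $0<s\le1$, $N>2s$, and $\Omega\subset\R^N$ is a smooth bounded domain. The space $D^s_0(\Omega)$ is the closure of $C_c^\infty(\Omega)$ for the norm $\|u\|=\|(-\Delta)^{s/2}u\|_{L^2(\R^N)}$.

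There is no positive solution if $\Omega$ is star-shaped \cite{Po,FW,RS2}. For $s=1$ there is one if $\Omega$ has a small hole \cite{Co}, if it has nontrivial homology \cite{BC}, and also in certain contractible domains \cite{Da,Di,Pa}. Fractional counterparts for small holes and for contractible domains are in \cite{SSS,MSS}.

Much less is known about sign-changing solutions. They have been found with the help of symmetries \cite{KW,CF,GLPY}, or as perturbations near a shrinking hole \cite{CW,GMP,DM}. Hern\'andez-Santamar\'ia and Salda\~na \cite{HS} carried out the symmetric approach for every order $s>0$. The existence of infinitely many sign-changing solutions in a general domain with nontrivial homology is posed as an open problem in \cite{GLPY}.

Our main purpose is to show that infinite multiplicity needs neither symmetry nor topology. It is caused by the presence of a positive solution. Let
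\[
J(u):=\frac12\|u\|^2-\frac1{2^\star_s}\int|u|^{2^\star_s},\qquad
J_+(u):=\frac12\|u\|^2-\frac1{2^\star_s}\int u_+^{2^\star_s},\qquad J^c:=\{J_+<c\},
\]
and let $S$ be the energy of a positive entire solution. Homology is always taken with coefficients in $\mathbb Z_2$. Consider the condition
\begin{itemize}
\item[(T)] $H_*(J^{c''},J^{c'})\neq0$ for some $0<c'<c''$ with $[c',c'']\cap S\N=\emptyset$.
\end{itemize}
It says that the sublevel sets change their topology away from the energies of sums of bubbles.

\begin{theo}\label{main1}
Let $\frac12<s\le1$ and let $\Omega$ be any smooth bounded domain. Assume that \eqref{P} has a nondegenerate positive solution, or that \textnormal{(T)} holds. Then \eqref{P} has a sequence of sign-changing solutions $u_n$ with $J(u_n)\to\infty$. This sequence converges in $L^1(\Omega)$ to a positive solution.
\end{theo}

We have not found such a statement in the literature, even for $s=1$. It has the following consequence.

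\begin{cor}\label{contractible}
Let $N\ge3$ and $\frac12<s\le1$. There is a nonempty $C^1$-open set of smooth contractible domains in which \eqref{P} has infinitely many sign-changing solutions.
\end{cor}

When the domain has some topology, neither $s>\frac12$ nor an assumption on the positive solutions is needed.

\begin{theo}\label{main2}
Let $0<s\le1$ and assume that $H_m(\Omega)\ne0$ for some $m\ge1$. Then \eqref{P} has infinitely many solutions. More precisely:
\begin{enumerate}
\item If \textnormal{(T)} holds, then so does the conclusion of Theorem \ref{main1}.
\item If \textnormal{(T)} fails, then the set of positive solutions with energy $jS$ is noncompact for some $j\in\N$.
\item Condition \textnormal{(T)} is stable under $C^1$-small perturbations of the domain. It holds in $\{\dist(\cdot,\Omega)<t\}$ for some arbitrarily small $t>0$.
\end{enumerate}
\end{theo}

So the question in \cite{GLPY} has a positive answer for an open and dense set of domains. We do not know whether the second alternative can occur. Nor do we treat $s>1$, because the positivity of the Green function is used throughout.

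Our solutions look like a positive solution $v$ minus $k$ bubbles, with $k$ large. This ansatz goes back to \cite{DMPP} in $\R^N$ and was used in the annulus in \cite{GLPY}. The idea of taking $k$ as the large parameter comes from \cite{WY}. A minimax construction without symmetry for the critical Neumann problem appears in \cite{Neu}. In our setting there is no explicit approximate arrangement of the bubbles, so we allow all arrangements whose total interaction is small. The reduced energy is of the type introduced in \cite{BLR}: the bubbles attract each other, and they are repelled by $v$ and by the boundary.

If $k$ bubbles are placed at distance of order $k^{-1/(N-1)}$ from $\partial\Omega$, the energy barrier against their expansion is of order $k^{-1/(N-1)}$, wherever they are. This yields a minimax level very close to $J(v)+kS$. Three facts make this level critical:
\begin{itemize}
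\item the reduction is uniform in $k$, thanks to a pointwise interpolation inequality (Lemma \ref{interp});
\item clusters of bubbles cannot be held in equilibrium by the boundary alone (Lemma \ref{boundary});
\item for $s>\frac12$, the bubbles can be confined to a collar of $\partial\Omega$ by a constraint which is never active (Proposition \ref{apriori}).
\end{itemize}
The collar always has nontrivial homology. This is why no topology is required in Theorem \ref{main1}.

Section \ref{sec2} collects notation and known results. Section \ref{sec3} contains the reduction, and Section \ref{sec4} studies configurations in equilibrium. The sign-changing solutions are constructed in Section \ref{sec5}. In Section \ref{sec6} we produce the positive solutions, adapting the argument of \cite{BC}, and prove the results stated above.

\section{Preliminaries}\label{sec2}

\subsection{Functional framework}

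We write $\alpha:=N-2s$, $p:=2^\star_s-1$, $f(t):=|t|^{p-1}t$ and $D:=D^s_0(\Omega)$. The scalar product of $D$ is $\langle\cdot,\cdot\rangle$, the $L^q$-norm is $|\cdot|_q$, and $d(x):=\dist(x,\R^N\setminus\Omega)$. The constants in $\lesssim$ and $\asymp$ never depend on the number of bubbles.

Let $\cG$ be the Green operator of $(-\Delta)^s$ in $\Omega$. Its kernel is $G=\Gamma-H$, where $\Gamma(x,y)$ is a constant multiple of $|x-y|^{-\alpha}$. Let $\cX$ be the Banach space of continuous functions on $\Omega$ with $\sup|\phi|/d^s<\infty$. Then $\cG:L^\infty(\Omega)\to\cX$ is compact \cite{RS1}, and solutions of \eqref{P} belong to $\cX\cap C^1(\Omega)$. By \cite{Zh,CS},
\begin{equation}\label{green}
G(x,y)\asymp\frac{d(x)^sd(y)^s}{|x-y|^\alpha(d(y)+|x-y|)^{2s}}.
\end{equation}
Comparison with tangent balls gives $0\le H(x,y)\lesssim d(y)^{-\alpha}$, and $H(x,y)\asymp d(y)^{-\alpha}$ if $|x-y|\le d(y)/2$. A nonnegative function $w$ which is $s$-harmonic in $B(x,r)$ satisfies $|\nabla^jw(x)|\le C_jr^{-j}w(x)$. We apply this to $G$ and $H$ without comment.

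In the half-space $\R^N_+$,
\begin{equation}\label{half}
G_+(x,y)=c|x-y|^{-\alpha}\int_0^{4x_Ny_N/|x-y|^2}\frac{t^{s-1}}{(1+t)^{N/2}}\,dt,\qquad H_+(x,x)=c'x_N^{-\alpha}.
\end{equation}
Given $x_n\to\partial\Omega$, \emph{blowing up at $x_n$} means moving and dilating $\Omega$ so that $x_n$ becomes $e_N$ and its nearest boundary point becomes $0$. The rescaled kernels satisfy $G_n\to G_+$ and $H_n\to H_+$, locally in $C^1$ and off the diagonal for $G_n$. This follows again by comparison with tangent balls. Moreover,
\begin{equation}\label{far}
G_n(\cdot,y_n)/G_n(e_N,y_n)\to x_N^s\quad\text{in }C^1_{loc}(\R^N_+)\qquad\text{if }|y_n|\to\infty .
\end{equation}
Indeed, by \eqref{green} the tails of these quotients are negligible, and every limit is $s$-harmonic in $\R^N_+$ and comparable to $(x_N)_+^s$. Then the Liouville theorem \cite[Theorem 4.1]{RS3} applies.

Let $U=c(1+|x|^2)^{-\alpha/2}$ solve $(-\Delta)^sU=U^p$ in $\R^N$, so that $S=\frac sN\int U^{p+1}$. Put $U_{\xi,\mu}:=\mu^{-\alpha/2}U((\cdot-\xi)/\mu)$. The solutions of the linearized equation with $|\phi|\lesssim U$ are spanned by $Z_0=x\cdot\nabla U+\frac\alpha2U$ and $Z_l=\partial_lU$, $1\le l\le N$; see \cite{BE,DDS}.

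We use two known compactness results. The first combines \cite{St,PP} with \cite{CLO,FW}. The second is \cite[Theorem 1.1]{CK}.

\begin{theo}\label{known}
\textnormal{(a)} Up to a subsequence, a Palais--Smale sequence of $J_+$ has the form
\[
u_n=v+\sum_{i=1}^kU_{\xi_i,\mu_i}+o(1)
\]
in $D^s_0(\R^N)$. Here $v\ge0$ solves \eqref{P}, $\mu_i/d(\xi_i)\to0$, $\mu_i\mu_j/(\mu_i^2+\mu_j^2+|\xi_i-\xi_j|^2)\to0$ for $i\ne j$, and $J_+(u_n)\to J(v)+kS$.

\textnormal{(b)} Let $u_n>0$ be bounded in $D$ and solve $(-\Delta)^su_n=u_n^{p-\eps_n}$ in $\Omega$, with $\eps_n\downarrow0$. Then a subsequence either converges in $D$ to a solution of \eqref{P}, or has the form in \textnormal{(a)} with $v=0$.
\end{theo}

\subsection{Essential sets of positive solutions}

\begin{lem}\label{background}
Let $\cK\subset D$ be a compact set of positive solutions. There is $\psi_0\in C_c^\infty(\Omega;\R^n)$ with the following property. Let $Pu:=\int u\psi_0$. For $y$ near $P\cK$ there is $v=v(y)\in\cX$, depending analytically on $y$, such that
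\[
(-\Delta)^sv=h_0:=v^p+\nabla\varphi(y)\cdot\psi_0,\qquad Pv=y,\qquad v\asymp d^s,\qquad h_0\asymp v^p,
\]
where $\varphi(y):=J(v(y))$ is analytic. Moreover:
\begin{enumerate}
\item[\textnormal{(a)}] If $u\in D$ is near $\cK$, then $J_+$ does not increase along the segment from $u$ to $v(Pu)$. If $u$ is a solution, then $u=v(Pu)$.
\item[\textnormal{(b)}] The map $(\phi,\lambda)\mapsto(\phi-\cG(f'(v)\phi+\lambda\cdot\psi_0),P\phi)$ is invertible on $\cX\times\R^n$.
\end{enumerate}
\end{lem}

\begin{proof}
By compactness, we can choose $\psi_0$ with independent components and $r_0>0$ such that $J_+''(u)[\phi,\phi]\ge\frac12\|\phi\|^2$ whenever $P\phi=0$ and $\dist(u,\cK)<r_0$. After adding components, two points of $\cK$ with the same image under $P$ are at distance less than $r_0$. By convexity they coincide.

On $\cK$, the map in (b) is injective and Fredholm of index zero. The map $v\mapsto\cG(v^p)$ is analytic in $\cX$ near functions comparable to $d^s$. So the analytic implicit function theorem solves $(-\Delta)^sv=v^p+\lambda\cdot\psi_0$, $Pv=y$ near each point of $\cK$, and then $\lambda=\nabla\varphi$. By convexity, $v(y)$ is the only critical point and the minimizer of $J_+$ on $\{Pu=y\}$ near $\cK$. Hence the local solutions agree, and (a) holds.
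\end{proof}

The argument for \eqref{far} shows that $v/v(x_n)\to x_N^s$ in $C^1_{loc}(\R^N_+)$ when we blow up at $x_n$. In particular, $\nabla d\cdot\nabla v\gtrsim v/d$ near $\partial\Omega$. Near a critical point $y_0$ of $\varphi$, the \L ojasiewicz inequality \cite{Lo} gives
\begin{equation}\label{loj}
|\varphi(y)-\varphi(y_0)|\le C|\nabla\varphi(y)|^{1+\gamma}\qquad\text{for some }\gamma>0.
\end{equation}
So all solutions close to a given positive solution have the same energy.

We call $\cK$ \emph{essential} if $J$ has a constant value $c_0$ on $\cK$ and $P\cK$ has a bounded open neighborhood $\cN$ with the following properties. Lemma \ref{background} holds on $\overline\cN$, the critical points of $\varphi$ in $\overline\cN$ are those in $P\cK$, and
\begin{itemize}
\item[(E)] for each open neighborhood $\cN_1\subset\cN$ of $P\cK$ there is $t_0>0$ such that, for all $\delta\in(0,t_0)$, the map
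\[
H_*(\cN_1\cap\{\varphi<c_0+\delta\},\cN_1\cap\{\varphi<c_0-t_0\})\to H_*(\cN,\cN\cap\{\varphi<c_0-\delta\})
\]
is nonzero.
\end{itemize}
By the Morse lemma, a nondegenerate positive solution is an essential set.

\subsection{Configurations}

Fix $\rho\in C^\infty(\overline\Omega)$ with $d\lesssim\rho\le d/4$. Fix a cutoff $0\le\chi\le1$ supported in $B(0,1)$ and equal to $1$ on $B(0,\frac12)$.

A \emph{configuration} consists of a function $v=v(y)$ as in Lemma \ref{background}, a sign $\sigma=\pm1$, and pairs $(\xi_i,\mu_i)\in\Omega\times(0,\infty)$, $1\le i\le k$. We set $d_i:=d(\xi_i)$, $\rho_i:=\rho(\xi_i)$, $\xi_{ij}:=\xi_i-\xi_j$, and
\[
U_i:=U_{\xi_i,\mu_i},\qquad h_i:=\chi\Big(\frac{\cdot-\xi_i}{\rho_i}\Big)U_i^p,\qquad w_i:=\cG h_i,\qquad q_i:=\mu_i^{\alpha/2}\int U^p .
\]
We call $q_i$ the charge of the $i$-th bubble. With $w_0:=v$, $\sigma_0:=1$ and $\sigma_i:=\sigma$ for $i\ge1$, let
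\[
\bar u:=\sum_{i=0}^k\sigma_iw_i,\qquad W:=\sum_{i=0}^kw_i,\qquad \|\phi\|_*:=\sup_\Omega\frac{|\phi|}W .
\]
The interactions of a bubble with $v$, with the boundary and with another bubble are measured by
\[
a_i:=q_i\rho_i^s,\qquad r_i:=q_i^2\rho_i^{-\alpha},\qquad
b_{ij}:=\frac{a_ia_j}{(\mu_i^2+\mu_j^2+|\xi_{ij}|^2)^{\alpha/2}(\rho_i^2+\rho_j^2+|\xi_{ij}|^2)^s}.
\]
Put $I_i:=a_i+r_i+\sum_{j\ne i}b_{ij}$ and $I:=\sum_iI_i$. If $I$ is small, then $\mu_i\ll d_i$, and \eqref{green} gives
\begin{equation}\label{wi}
w_i(x)\asymp\frac{a_i\,d(x)^s}{(\mu_i+|x-\xi_i|)^\alpha(d_i+|x-\xi_i|)^{2s}},\qquad |w_i-U_i|\lesssim q_id_i^{-\alpha}.
\end{equation}
Consequently $h_i\lesssim w_i^p$, $\langle v,w_i\rangle\asymp a_i$ and $\langle w_i,w_j\rangle\asymp b_{ij}$.

In what follows, $o(1)$ refers to an arbitrary sequence of configurations with $I\to0$. It is uniform in the index $i$, and \emph{$k$ may vary along the sequence}.

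\section{Uniform bounds and asymptotic estimates}\label{sec3}

Call $w\in D$ a \emph{potential} if $\langle w,\phi\rangle\ge0$ for all $0\le\phi\in D$. Since $s\le1$, the minimum of two potentials is a potential \cite[Section 2.2]{FOT}. The next inequality is in the spirit of \cite{KV}.

\begin{lem}\label{interp}
If $W$ is a potential and $|V|\le W$, then $\cG(|V|^p)\lesssim|V|_{p+1}^{p-1}\,W$.
\end{lem}

\begin{proof}
Let $Z=\cG g$ with $0\le g\in C_c^\infty(\Omega)\setminus\{0\}$, and let $M:=\langle W,Z\rangle=\int gW$. For $t>0$, the potential $w=\min\{W,tZ\}$ satisfies $\|w\|^2\le\langle w,W\rangle\le tM$. By the Sobolev inequality,
\[
\int\min\{|V|,tZ\}^{p+1}\lesssim(tM)^{(p+1)/2}.
\]
Split $\Omega$ into $\{|V|>TZ\}$ and the sets $\{tZ<|V|\le2tZ\}$ with $t=2^{-j}T$, $j\ge1$. This gives
\[
\int g\,\cG(|V|^p)=\int|V|^pZ\lesssim T^{-1}|V|_{p+1}^{p+1}+T^{(p-1)/2}M^{(p+1)/2}.
\]
For $T=|V|_{p+1}^2/M$ the right-hand side equals $2|V|_{p+1}^{p-1}\int gW$. Since $g$ is arbitrary, the claim follows.
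\end{proof}

For $0\le i\le k$ let $E_i:=\{W-w_i\le I^{1/4}w_i\}$. These sets are disjoint. Let $E_*$ be the complement of their union.

\begin{lem}\label{error}
We have
\[
\cG(W^p1_{E_*})=o(1)W,\qquad \cG(W^p)\lesssim W,\qquad \cG\Big|f(\bar u)+\nabla\varphi\cdot\psi_0-\sum_{i=0}^k\sigma_ih_i\Big|=o(1)W.
\]
The last two estimates remain true if some of the $w_i$ are omitted. If $w_0$ is omitted, so is the term $\nabla\varphi\cdot\psi_0$.
\end{lem}

\begin{proof}
The function $V:=\min_i(W-w_i)$ is a potential, and $V\le W$. So
\[
\|V\|^2\le\sum_i\langle V,w_i\rangle\le\sum_i\langle W-w_i,w_i\rangle\lesssim I.
\]
On $E_*$ we have $W\le2I^{-1/4}V$, and hence $|W1_{E_*}|_{p+1}\lesssim I^{1/4}$. Lemma \ref{interp} gives the first estimate. It also gives $\cG(w_i^p)\lesssim w_i$, and the second estimate follows because $W\le2w_i$ on $E_i$.

On $E_i$ we have $f(\bar u)-\sum_j\sigma_jw_j^p=o(1)w_i^p$. For $i\ge1$, the function $|w_i^p-h_i|\lesssim w_i^p$ tends to zero in $L^{(p+1)/p}$, so $\cG|w_i^p-h_i|=o(1)w_i$ by Lemma \ref{interp}. This proves the third estimate. The same proof applies to partial sums.
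\end{proof}

\subsection{The reduction}

Choose $\psi\in C_c^\infty(B(0,1);\R^{N+1})$ whose components satisfy $\int\psi^lU=0$ and $\int\psi^lZ_m=\delta_{lm}$. For $i\ge1$ let $\psi_i:=\mu_i^{-(N+2s)/2}\psi((\cdot-\xi_i)/\mu_i)$. For $\lambda=(\lambda_0,\dots,\lambda_k)$, write $\lambda\cdot\Psi:=\sum_{i=0}^k\lambda_i\cdot\psi_i$ and $|\lambda|:=\max|\lambda_i|$. Put $\bar\lambda:=(\nabla\varphi(y),0,\dots,0)$.

A pair $(u,\lambda)$ is \emph{adapted} to the configuration if
\begin{equation}\label{adapted}
(-\Delta)^su=h:=f(u)+\lambda\cdot\Psi,\qquad \|u-\bar u\|_*+|\lambda-\bar\lambda|=o(1).
\end{equation}
For a vector field $X$ let $T_Xu:=X\cdot\nabla u+\frac\alpha{2N}(\operatorname{div}X)u$. The \emph{force} on the $i$-th bubble in the direction $X$ is
\[
\mathcal F_i(X):=-\int(\lambda_i\cdot\psi_i)\,T_Xu .
\]

\begin{prop}\label{reduction}
There is $\eta_0>0$, independent of $k$, such that the following holds for $y\in\overline\cN$ and $I<\eta_0$. There is an adapted pair, of class $C^1$ in the parameters, with $Pu=y$ and $\int\psi_iu=0$ for $i\ge1$. The function $F:=J(u)$ is of class $C^2$, and
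\begin{gather}
\nabla_yF=\lambda_0,\qquad \mu_i\partial_{\mu_i}F=\mathcal F_i(x-\xi_i),\qquad e\cdot\nabla_{\xi_i}F=\mathcal F_i(e)\quad(e\in\R^N),\label{derivatives}\\
|\nabla_yF-\nabla\varphi|+\int|h-h_0|\,v\lesssim I.\label{linear}
\end{gather}
\end{prop}

\begin{proof}
\emph{Step 1: The linear estimate.} Let
\[
L(\phi,\lambda):=\Big(\phi-\cG(f'(\bar u)\phi+\lambda\cdot\Psi),\ \big(\textstyle\int\psi_i\phi\big)_{i=0}^k\Big).
\]
We claim that $\|\phi\|_*+|\lambda|\lesssim\|L(\phi,\lambda)\|$ for small $I$, where the target carries the norm $\|\cdot\|_*+|\cdot|$. Otherwise there is a sequence with $I\to0$, $\|\phi\|_*+|\lambda|=1$ and $L(\phi,\lambda)\to0$. By Lemma \ref{error},
\[
\phi=\sum_{i=0}^k\cG g_i+o(1)W,\qquad g_i:=f'(w_i)\phi1_{E_i}+\lambda_i\cdot\psi_i,\qquad |g_i|\lesssim w_i^p .
\]
Take any sequence of indices $i\ge1$, and rescale so that $U_i$ becomes $U$. Since $\int h_i(W-w_i)\lesssim I$, we have $\phi-\cG g_i\to0$ in $L^1_{loc}$ and $1_{E_i}\to1$ locally in measure. Along a subsequence, $\cG g_i$ converges locally uniformly to a solution of
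\[
(-\Delta)^s\phi_\infty=pU^{p-1}\phi_\infty+\lambda_\infty\cdot\psi,\qquad|\phi_\infty|\lesssim U,\qquad\int\psi\phi_\infty=0.
\]
Testing with $Z_l$ gives $\lambda_\infty=0$, and then $\phi_\infty=0$ by nondegeneracy. Thus $\lambda_i\to0$ and $|g_i|_{(p+1)/p}\to0$. Lemma \ref{interp} gives $\cG|g_i|=o(1)w_i$. For $i=0$ the same argument applies without rescaling, by Lemma \ref{background}(b). So $\|\phi\|_*+|\lambda|\to0$, a contradiction.

\emph{Step 2: Existence.} The operator $L$ is Fredholm of index zero, so it is uniformly invertible. By Lemma \ref{error} and \eqref{wi}, $(\bar u,\bar\lambda)$ solves the equation and the constraints up to an error $o(1)$. Since $\cG(W^p)\lesssim W$, replacing $\bar u$ by $\bar u+\phi$ changes $L$ by $O(\|\phi\|_*^{\min\{1,p-1\}})$ in norm, for $\|\phi\|_*\le1$. The contraction principle gives $(u,\lambda)$, and the implicit function theorem gives its $C^1$ dependence. Since $J'(u)=\lambda\cdot\Psi$, differentiating the constraints yields \eqref{derivatives}. In particular $F\in C^2$.

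\emph{Step 3: Proof of \eqref{linear}.} Let $\phi:=u-v$, $W':=W-v$ and $\lambda':=\lambda_0-\nabla\varphi$. Then $P\phi=0$ and $(-\Delta)^s\phi=f'(v)\phi+\lambda'\cdot\psi_0+R$. Since $|\phi|\le o(1)v+2W'$,
\[
|R|\le o(1)v^{p-1}|\phi|+C(v^{p-1}W'+W'^p).
\]
Using $\cG(W'^p)\lesssim W'$, we get $\int|R|v\le o(1)\int v^p|\phi|+CI$.

By Lemma \ref{background}(b) there is $\zeta$ with $|\zeta|\lesssim v$ such that $(-\Delta)^s\zeta-f'(v)\zeta-v^p\operatorname{sign}\phi$ is a combination of the components of $\psi_0$, and $P\zeta$ is a unit vector with $\lambda'\cdot P\zeta=-|\lambda'|$. Testing with $\zeta$ gives $\int v^p|\phi|+|\lambda'|=\int R\zeta$. Hence $\int v^p|\phi|+|\lambda'|+\int|R|v\lesssim I$.
\end{proof}

\subsection{The force on a bubble}

Let $\ell_i:=\mu_iI_i^{-1/\alpha}$. This is the distance up to which $w_i$ dominates. We have
\[
q_i\ell_i^{-\alpha}\asymp I_i/q_i,\qquad \mu_i\ll\ell_i\lesssim d_i,\qquad \ell_i^N\lesssim a_i.
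\]
If $\mu_j\ge\mu_i$, then $b_{ij}\le I_i$ gives $\mu_j+|\xi_{ij}|\gtrsim\ell_i$. Fix $\theta>0$ so small that $\mu_j+|\xi_{ij}|\ge8\theta\ell_i$ in this case, and that $\rho_i\ge8\theta\ell_i$. We shall decrease $\theta$ twice more, by fixed amounts.

Let $B_i:=B(\xi_i,\theta\ell_i)$. The index $i$ is \emph{isolated} if $4B_i$ contains no $\xi_j$ with $\mu_j<\mu_i$. In that case \eqref{wi} gives
\begin{equation}\label{clean}
q_iw_j(\xi_i)\asymp b_{ij}\quad(j\ne0,i),\qquad W-w_i\lesssim I_i/q_i\lesssim w_i\quad\text{in }2B_i .
\end{equation}
The constants here do not depend on $\theta$. If all indices are isolated, then $|\xi_{ij}|\ge4\theta\max\{\ell_i,\ell_j\}$ for all $i\neq j$. Define
\[
\Theta_i(x):=q_iH(x,\xi_i)-\sigma\sum_{0\le j\le k,\ j\ne i}\sigma_j\int_{\Omega\setminus2B_i}G(x,x')h_j(x')\,dx' .
\]

\begin{lem}\label{force}
Let $(u,\lambda)$ be adapted and let $i$ be isolated. Then, for $|e|=1$,
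\[
\mathcal F_i(x-\xi_i)=\tfrac\alpha2q_i\Theta_i(\xi_i)+o(I_i),\qquad
\mathcal F_i(\ell_ie)=\ell_iq_i\,e\cdot\nabla\Theta_i(\xi_i)+o(I_i).
\]
Moreover,
\begin{equation}\label{theta}
\Theta_i(\xi_i)=q_iH(\xi_i,\xi_i)-\sigma v(\xi_i)-\sum_{j\ne0,i}w_j(\xi_i)+o(I_i/q_i).
\end{equation}
\end{lem}

\begin{proof}
Put $\widehat W:=W-w_i$. By \eqref{clean},
\begin{equation}\label{small}
\ell_i^{2s}\,\widehat W^{p-1}\lesssim(\mu_i/\ell_i)^{2s}=o(1)\qquad\text{in }2B_i.
\end{equation}
Since $\sum_{j\ne i}h_j\lesssim\widehat W^p$, this gives \eqref{theta}.

Let $X_0$ be $x-\xi_i$ or $\ell_ie$, and let $X:=\chi((x-\xi_i)/(2\theta\ell_i))X_0$. We have $\int f(u)T_Xu=0$. For $j\ne i$, move $T_X$ onto $\psi_j$ by integrating by parts. If $j\geq1$ and the support of $\psi_j$ meets $2B_i$, then $\mu_j\gtrsim\ell_i$. So these terms add up to $O(\int_{2B_i}\widehat W^pw_i)$, which is $o(I_i)$ by \eqref{small}. Since $u=\cG h$, symmetrization gives
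\[
\mathcal F_i(X_0)=-\frac12\iint K(x,x')h(x)h(x')+o(I_i),\qquad K:=(T_X^x+T_X^{x'})G .
\]
We have $|K|\lesssim G$, and $K=0$ if neither variable is in $2B_i$. On $B_i\times B_i$, conformal invariance of $\Gamma$ gives $K=-(T_X^x+T_X^{x'})H$. By \eqref{adapted} and \eqref{clean},
\begin{equation}\label{core}
\int_{B_i}|h-\sigma U_i^p|=o(q_i),\qquad\int_{B_i}U_i^p\,|x-\xi_i|=o(q_i\ell_i).
\end{equation}
We now split the double integral into three parts.

Pairs with a variable in $2B_i\setminus\frac12B_i$ contribute at most a constant times $\int_{2B_i\setminus\frac12B_i}W^{p+1}$. This is $O(I_i^{N/\alpha})=o(I_i)$.

Pairs with both variables in $\frac12B_i$ contribute $q_i^2\,T_{X_0}H(\cdot,\xi_i)(\xi_i)+o(r_i)$, by \eqref{core}.

In the remaining pairs, one variable is in $\frac12B_i$ and the other is outside $2B_i$. By \eqref{core}, they contribute $-\sigma q_i\,T_{X_0}\cG\big(\sum_{j\ne i}\sigma_jh_j1_{\Omega\setminus2B_i}\big)(\xi_i)+o(I_i)$, provided that
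\begin{equation}\label{outside}
\int_{\Omega\setminus2B_i}G(\xi_i,\cdot)\Big|h-\sum_{j\ne i}\sigma_jh_j\Big|=o(I_i/q_i).
\end{equation}
To prove \eqref{outside}, let $\widehat u:=\bar u-\sigma w_i$. For each $\eps>0$,
\[
|f(u)-f(\widehat u)|\le(\eps+o(1))\widehat W^p+C_\eps w_i^p.
\]
Also $\int_{\Omega\setminus2B_i}G(\xi_i,\cdot)w_i^p=o(q_i\ell_i^{-\alpha})$. Now apply Lemma \ref{error} with $w_i$ omitted, and use $\widehat W(\xi_i)\lesssim I_i/q_i$.
\end{proof}

\section{Configurations in equilibrium}\label{sec4}

In this section we consider sequences of configurations with $k\ge1$ and $I\to0$, subject to the following conditions on scales and positions:
\begin{itemize}
\item[(S)] $q_i\Theta_i(\xi_i)\ge-o(I_i)$ for every isolated $i$;
\item[(P)] $\ell_iq_i\nabla\Theta_i(\xi_i)=o(I_i)$ for every isolated $i$.
\end{itemize}

\begin{lem}\label{separation}
Assume \textnormal{(S)}. Then eventually all indices are isolated, and $I_i\lesssim a_i+r_i$. If $\sigma=1$, then $I_i\lesssim r_i$.
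\end{lem}

\begin{proof}
For isolated $i$, the bounds follow from \eqref{clean} and \eqref{theta}, with constants independent of $\theta$. Suppose that some index is not isolated, and take such an $i$ with $\mu_i$ minimal. There is $\xi_j\in4B_i$ with $\mu_j<\mu_i$. Then $j$ is isolated and $d_j\asymp d_i$, so
\[
\theta^{-\alpha}\frac{q_j}{q_i}I_i\lesssim b_{ij}\le I_j\lesssim a_j+r_j\lesssim\frac{q_j}{q_i}I_i .
\]
This is impossible if $\theta$ is small.
\end{proof}

\begin{lem}\label{boundary}
Assume \textnormal{(S)} and \textnormal{(P)}. Then eventually $\sigma=-1$, and $\Lambda:=\max_ir_i/a_i$ is bounded. In particular $I_i\lesssim a_i$.
\end{lem}

\begin{proof}
Suppose not. By Lemma \ref{separation}, along a subsequence either $\sigma=1$ and $\Lambda\gtrsim1$, or $\sigma=-1$ and $\Lambda\to\infty$. Let the maximum be attained at $i=1$. Since $r_1\asymp\Lambda^2d_1^N$, we have $d_1\to0$. Blow up at $\xi_1$ and normalize $q_1=1$. In the new units, $v\asymp d^s/\Lambda$, and Lemma \ref{separation} gives
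\begin{equation}\label{units}
q_i\lesssim d_i^{N-s},\qquad\sum_{j\ne i}q_jG(\xi_i,\xi_j)\lesssim q_id_i^{-\alpha}+o(1)d_i^s .
\end{equation}

\emph{Step 1: The limit.} The term $j=1$ in \eqref{units} bounds $q_i$ from below when $\xi_i$ stays in a compact subset of $\R^N_+$. Apply \eqref{units} to the smaller of two such charges. This gives $|\xi_{ij}|\gtrsim\max\{d_i,d_j\}$. So a subsequence converges locally to a nonempty, at most countable family $(\xi_i,q_i)$ in $\R^N_+\times(0,\infty)$. It is separated in this way, and it satisfies \eqref{units} with $G_+$ and without the last term. Along the sequence, these indices have $I_i\asymp r_i$ and $\ell_i\asymp d_i$.

We pass to the limit in the $N$-th component of (P).
\begin{itemize}
\item By \eqref{units}, the total charge in a ball $B(x,d(x)/2)$ is $O(d(x)^{N-s})$. So the bubbles in $\{|x|\le L,\ d\le t\}$ contribute $O(t)$, for each fixed $L$.
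\item The rescaled $h_0$ tends to zero locally. If $\sigma=-1$, its whole contribution is $O(1/\Lambda)=o(1)$.
\item By \eqref{far}, $\partial_{x_N}G_n(\xi_i,x')\ge0$ when $|x'|\ge L$, for $L$ and $n$ large. So all the other distant sources have the same sign.
\end{itemize}
Using \eqref{half} and letting $L\to\infty$, we obtain, with $c>0$,
\begin{equation}\label{vertical}
c\,q_id_i^{-\alpha-1}+\sum_{j\ne i}q_j\,\partial_{x_N}G_+(\xi_i,\xi_j)\le0\qquad\text{for all }i .
\end{equation}

\emph{Step 2: No such family exists.} For small $\eps>0$ let $\zeta(x):=x_N^\eps e^{-\eps|(x_1,\dots,x_{N-1})|}1_{\{x_N\le2\}}$ and $\zeta_i:=\zeta(\xi_i)$. By separation and \eqref{units},
\[
0<\Sigma:=\sum_i\zeta_iq_i^2d_i^{-\alpha-1}\lesssim\sum_i\zeta_id_i^{N-1}<\infty .
\]
If $d_i\le d_j$, then $\zeta_j-\zeta_i\le2\eps|\xi_{ij}|(\zeta_i/d_i+\zeta_j/d_j)$.

By \eqref{half}, $G_+=g(|x-y|^2,x_Ny_N)$, with $\partial_2g>0$ and $0<-\partial_1g\le\frac N2G_+/|x-y|^2$. Hence
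\begin{align*}
\zeta_i\partial_{x_N}G_+(\xi_i,\xi_j)+\zeta_j\partial_{x_N}G_+(\xi_j,\xi_i)
&\ge2\partial_1g\,(\zeta_j-\zeta_i)(d_j-d_i)\\
&\ge-2N\eps\,G_+(\xi_i,\xi_j)\Big(\frac{\zeta_i}{d_i}+\frac{\zeta_j}{d_j}\Big).
\end{align*}
Multiply \eqref{vertical} by $\zeta_iq_i$ and sum over $i$. The double sum converges absolutely, by \eqref{units} and the bound $|\nabla_xG_+(\xi_i,\xi_j)|\lesssim G_+(\xi_i,\xi_j)/d_i$. Using \eqref{units} once more, we get $(c-C\eps)\Sigma\le0$. This is a contradiction for small $\eps$.
\end{proof}

\begin{lem}\label{many}
Assume that $u$ solves \eqref{P} and $\|u-\bar u\|_*+|\nabla\varphi(y)|=o(1)$. Then eventually $\sigma=-1$, and $k\to\infty$.
\end{lem}

\begin{proof}
The pair $(u,0)$ is adapted and all forces vanish. By Lemma \ref{force}, (P) holds, and (S) holds with equality. So $\sigma=-1$ and $I_i\asymp a_i\asymp\ell_i^\alpha d_i^{2s}$, by Lemmas \ref{separation} and \ref{boundary}.

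Suppose that $k$ is bounded. Pass to a subsequence, and let $a_1=\max a_i$. Let $\mathcal T$ be the set of $i$ for which $|\xi_{i1}|/\ell_1$ and $a_1/a_i$ are bounded. For $i\in\mathcal T$ we have $d_i\asymp d_1$ and $\ell_i\asymp\ell_1$. For $i\in\mathcal T$ and $j\notin\mathcal T$ we have $b_{ij}=o(a_1)$. Indeed, either $b_{ij}\le I_j=o(a_1)$, or $b_{ij}\lesssim a_1(\ell_1/|\xi_{ij}|)^\alpha=o(a_1)$.

Rescale lengths by $\ell_1$. The bubbles in $\mathcal T$ converge to a critical point, with distinct positions and positive charges, of
\[
\sum_iq_iv_\infty(\xi_i)+\frac12\sum_iq_i^2H_\infty(\xi_i,\xi_i)-\frac12\sum_{i\ne j}q_iq_jG_\infty(\xi_i,\xi_j).
\]
If $d_1/\ell_1\to\infty$, the limit domain is $\R^N$ and $v_\infty$ is a positive constant. Otherwise it is $\R^N_+$ and $v_\infty$ is a positive multiple of $x_N^s$. The map $(\xi,q)\mapsto(t\xi,t^{\alpha/2}q)$ preserves the last two sums and multiplies the first by a positive power of $t$. So there is no such critical point.
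\end{proof}

\begin{cor}\label{compact}
If a sequence of positive solutions converges weakly in $D$ to $v\ne0$, then it converges strongly.
\end{cor}

\begin{proof}
Otherwise Theorem \ref{known}(a) gives configurations with $\sigma=1$, $k\ge1$, $I\to0$ and $|\phi|_{p+1}\to0$, where $\phi:=u_n-W$. Each $\|\phi\|_*$ is finite, because $u_n\in\cX$. We have $|f(u_n)-f(W)|\le\eps W^p+C_\eps|\phi|^p$. So Lemmas \ref{interp} and \ref{error} give
\[
\|\phi\|_*\le C\eps+o(1)+o(1)\|\phi\|_*.
\]
Thus $\|\phi\|_*\to0$, contrary to Lemma \ref{many}.
\end{proof}

\section{Existence of sign-changing solutions}\label{sec5}

\begin{theo}\label{crown}
Let $\cK$ be an essential set. Assume that $s>\frac12$, or that $H_m(\Omega)\ne0$ for some $m\ge1$. Then there are sign-changing solutions $u_n$ of \eqref{P} with $J(u_n)\to\infty$ which converge in $L^1(\Omega)$ to an element of $\cK$.
\end{theo}

In this section $\sigma=-1$, $F$ is given by Proposition \ref{reduction}, and $c_*:=c_0+kS$. Let
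\[
\sA:=\sum_iq_iv(\xi_i),\qquad\sR:=\sum_iq_i^2H(\xi_i,\xi_i),\qquad\sB:=\sum_{i\ne j}q_iq_jG(\xi_i,\xi_j).
\]

\begin{lem}\label{energy}
If all indices are isolated, then $\sA+\sR+\sB\asymp I$ and
\[
\sum_i\mu_i\partial_{\mu_i}F=\tfrac\alpha2(\sA+\sR-\sB)+o(I),\qquad F=\varphi(y)+kS+\sA+\tfrac12(\sR-\sB)+o(I).
\]
\end{lem}

\begin{proof}
Since $|\xi_{ij}|\gg\mu_i+\mu_j$, we have $w_j(\xi_i)=(1+o(1))q_jG(\xi_i,\xi_j)$. The first two claims follow from this and Lemma \ref{force}.

Now replace every $\mu_i$ by $t\mu_i$, with $0<t\le1$. Then $t^\alpha I_i\le I_i(t)\lesssim t^{\alpha/2}I_i$. So $\ell_i$ does not increase, and all indices stay isolated. As $t\to0$ with $k$ fixed, $F\to\varphi(y)+kS$. Integrating the formula for the derivative in $dt/t$ gives the last claim.
\end{proof}

\subsection{An a priori estimate}

If $s>\frac12$, let $\mathcal O:=\{x\in\Omega:d(x)\le\tau\}$. Here $\tau$ is a small constant, chosen below, such that $\psi_0=0$ on $\{d\le2\tau\}$. If $s\le\frac12$, let $\mathcal O:=\Omega$.

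Let $\kappa>0$ be a small constant, also chosen below. Given small $\eta>0$, take a convex function $\beta\in C^2([0,(1+\kappa)\eta))$ which vanishes on $[0,\eta]$ and tends to infinity at the right endpoint. By convexity, $\beta(t)\le\kappa t\beta'(t)$. For $\varsigma>0$ consider
\[
\widetilde F:=F-\beta(I)\qquad\text{on}\qquad\mathcal M:=\{y\in\overline\cN,\ \xi_i\in\mathcal O,\ \mu_i\ge\varsigma,\ I<(1+\kappa)\eta\}.
\]
A point of $\mathcal M$ is \emph{critical} if all derivatives of $\widetilde F$ vanish, with two exceptions. If $\mu_i=\varsigma$, we only require $\partial_{\mu_i}\widetilde F\ge0$. If $s>\frac12$ and $d_i=\tau$, we only require $\nabla d(\xi_i)\cdot\nabla_{\xi_i}\widetilde F\le0$ for the normal derivative.

\begin{prop}\label{apriori}
There are $\eta_1,\kappa_1,C>0$, independent of $k$ and $\varsigma$, with the following property. If $\eta\le\eta_1$, then every critical point with $\widetilde F\le c_*+\kappa_1\eta$ satisfies
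\[
I<\eta,\qquad \xi_i\in\operatorname{int}\mathcal O,\qquad I_i\le Ca_i,\qquad |F-c_*|\le CI.
\]
\end{prop}

\begin{proof}
It suffices to prove these properties eventually along any sequence of critical points with $\eta\to0$ and $\widetilde F\le c_*+o(\eta)$. Write $\beta':=\beta'(I)\ge0$.

\emph{Step 1: The scale equations.} For isolated $i$, direct differentiation gives $\mu_i\partial_{\mu_i}I\asymp I_i$ and $\ell_i|\nabla_{\xi_i}I|\lesssim I_i$. So $\mu_i\partial_{\mu_i}F\gtrsim\beta'I_i$, and (S) holds. By Lemma \ref{separation}, all indices are isolated. Summing over $i$, we get $\sA+\sR-\sB\ge4c\beta'I-o(I)$ for some constant $c>0$. We choose $\kappa:=c$.

By \eqref{linear}, $|\nabla\varphi(y)|\lesssim I$. So $\varphi(y)=c_0+o(I)$, by \eqref{loj}. Lemma \ref{energy} now gives $|F-c_*|\lesssim I$ and
\[
\widetilde F-c_*\ge\tfrac12\sA+\kappa\beta'I-o(I).
\]
Thus
\begin{equation}\label{alternative}
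\text{either }I<\eta\text{ and }\beta'=0,\qquad\text{or }\ \sA=o(I)\text{ and }\beta'=o(1).
\end{equation}

\emph{Step 2: The constraint $d_i\le\tau$ is not active.} Let $s>\frac12$, suppose that $d_i=\tau$, and put $\mathbf n:=\nabla d(\xi_i)$. In this step the constants $c,C$ do not depend on $\tau$, while the terms $o(\cdot)$ may.

For every $j$ with $d_j\ge\tau/4$ we have $r_j=o(a_j)$. Hence $I_j\le Cq_jd_j^s$ and $\mu_j\le C\ell_j^2$. If $\theta$ is small, then $g_j:=-h1_{B_j}$ is comparable to $U_j^p1_{B_j}$ for these $j$. We define $g_j$ by the same formula for the other indices, and put $E:=\Omega\setminus\bigcup_jB_j$.

Since $s>\frac12$, the kernel $\nabla_x\Gamma$ is locally integrable. It is also antisymmetric. Compute $\int_{B_i}h\,\partial_{\mathbf n}u$ once from $h=f(u)+\lambda_i\cdot\psi_i$ and once from $u=\cG h$. This gives
\[
\mathbf n\cdot\nabla_{\xi_i}F=\int g_i\,\partial_{\mathbf n}\cG(h1_E)-\sum_{j\ne i}\int g_i\,\partial_{\mathbf n}\cG g_j+o(q_i).
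\]
Here the term with $H$ on $B_i\times B_i$ is $O(q_i^2)$. The integral of $|u|^{p+1}$ over $\partial B_i$ is $O(\ell_i^{N-1})=O(q_i\ell_i^{2s-1})$. Both are $o(q_i)$.

Consider the first integral. Let $x\in E\cap B(\xi_i,\tau/4)$, and let $\xi_l$ be the center nearest to $x$. By \eqref{wi}, $w_j(x)\lesssim w_j(\xi_l)$ for $j\ne l$, so $W(x)\lesssim I_l/q_l$. Hence $h1_E$ is bounded near $\xi_i$. Moreover $h1_E-h_0\to0$ in $L^1(d^s\,dx)$, by \eqref{linear} and $\sum_j|B_j|\lesssim I$. So the first integral equals $q_i(\partial_{\mathbf n}v(\xi_i)+o(1))$, which is at least $cq_i\tau^{s-1}$.

In the sum, the indices with $|\xi_{ij}|\ge\tau/4$ contribute $o(q_i)$, because $\sum_ja_j\to0$. The same holds for the part $H$ of the kernel. Since $d_j\le d_i$, we have
\begin{equation}\label{top}
\xi_{ij}\cdot\mathbf n\ge-C|\xi_{ij}|^2\qquad\text{for all }j.
\end{equation}
For $|\xi_{ij}|<\tau/4$, $x\in B_i$ and $x'\in B_j$, it follows that
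\[
-\partial_{\mathbf n}\Gamma(x,x')\ge-C|\xi_{ij}|^{-\alpha-2}\big(|\xi_{ij}|^2+|x-\xi_i|+|x'-\xi_j|\big).
\]
As $2s>1$, we have $\int g_j|x'-\xi_j|\le Cq_j\mu_j\le Cq_j|\xi_{ij}|^2$, and similarly for $g_i$. So these indices contribute at least $-C\sum_jb_{ij}\ge-Cq_i\tau^s$.

Finally, \eqref{top} gives $\mathbf n\cdot\nabla_{\xi_i}I\le CI_i/\tau$, and $\beta'=o(1)$. Altogether,
\[
\mathbf n\cdot\nabla_{\xi_i}\widetilde F\ge q_i\big(c\tau^{s-1}-C\tau^s-o(1)\big).
\]
We fix $\tau$ so small that this is eventually positive. This contradicts criticality.

\emph{Step 3: Conclusion.} Now $\nabla_{\xi_i}F=\beta'\nabla_{\xi_i}I=o(I_i/\ell_i)$ for all $i$, so (P) holds. Lemma \ref{boundary} gives $I_i\lesssim a_i$, and hence $I\lesssim\sA$. This excludes the second case in \eqref{alternative}.
\end{proof}

\subsection{A linking argument}

\begin{prop}\label{linking}
For each small $\eta>0$ there are $k\ge1$ and $\delta>0$ with the following property. For all small $\varsigma$, the function $\widetilde F$ has a critical point with $c_*+\delta\le\widetilde F\le c_*+\kappa_1\eta$.
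\end{prop}

\begin{proof}
Let $m\ge1$ be the top degree in which $\mathcal O$ has nontrivial homology. For small $t$, the hypersurface $\Gamma_t:=\{d=t\}$ carries a class $\mathfrak z$ which is nonzero in $H_m(\mathcal O)$. This is clear for the collar. For $\mathcal O=\Omega$ it follows from the Mayer--Vietoris sequence of $\overline\Omega$ and $\mathbb S^N\setminus\Omega$.

Fix an open neighborhood $\cN_1\Subset\cN$ of $P\cK$, and let $t_0$ be given by (E). By \eqref{linear}, $|\nabla_yF|$ is bounded below on $\overline\cN\setminus\cN_1$ when $\eta$ is small.

\emph{Step 1: The test family.} Let $t:=Lk^{-1/(N-1)}$, where $L$ is a large constant. For distinct points $\xi_1,\dots,\xi_k\in\Gamma_t$, put
\[
\mathsf G(\xi):=\sum_{i\ne j}G(\xi_i,\xi_j),\qquad\mathsf m(\xi):=k^2t^{2s}/\mathsf G(\xi).
\]
Divide $\Gamma_t$ into $O(t^{1-N})$ pieces of diameter at most $t/2$. By the Cauchy--Schwarz inequality, at least $cL^{N-1}k$ pairs lie in a common piece. So $\mathsf G\gtrsim L^{N-1}kt^{-\alpha}$ and $\mathsf m\lesssim t$.

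Give all the bubbles the same charge $q=\vartheta kt^s/\mathsf G(\xi)$, with $0<\vartheta\le T$. All indices are then isolated, and
\[
\sA\asymp\vartheta\mathsf m,\qquad\sB=\vartheta^2\mathsf m,\qquad\sR\le\sB/4,
\]
once $L$ is large. For fixed $T$ and large $k$ we have $I<\eta$, and Lemma \ref{energy} gives
\begin{equation}\label{upper}
\widetilde F\le\varphi(y)+kS+\mathsf m(\xi)\big(C\vartheta-\vartheta^2/4\big),
\end{equation}
with $C$ independent of $T$. Fix $T>4C$. Then fix $k$ so large that the last term in \eqref{upper} is always less than $\min\{t_0,\kappa_1\eta/2\}$.

\emph{Step 2: The dual set.} Let $\Delta_\varrho:=\{\xi:\min_{i\ne j}|\xi_{ij}|<\varrho\}$. By Lemma \ref{diagonal}, we can fix $\varrho>0$ so that $\mathfrak z^{\times k}\ne0$ in $H_*(\mathcal O^k,\Delta_\varrho)$.

Suppose that $\xi\notin\Delta_\varrho$ and that $I=\iota$ is very small. All indices are isolated, since $\ell_i^N\lesssim I$. Also $\sB\lesssim\varrho^{-N}I^2$, by \eqref{green}. Lemma \ref{energy} then gives $\widetilde F\ge\varphi(y)+kS+c\iota$.

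Fix such an $\iota$, smaller than all values of $I$ on the part of the test family where $\vartheta=T$ and $\xi\notin\Delta_\varrho$. Choose $0<\delta<\min\{c\iota/3,t_0,\kappa_1\eta/4\}$. Then $\Pi:=(y,\xi,I)$ is a map of pairs
\[
\big(\mathcal M\cap\{y\in\cN\},\{\widetilde F<c_*+2\delta\}\big)\to(\cN,\{\varphi<c_0-\delta\})\times(\mathcal O^k,\Delta_\varrho)\times(\R,\R\setminus\{\iota\}).
\]

\emph{Step 3: A nontrivial class.} Let $\mathfrak a$ be a relative cycle whose image under the map in (E) is nonzero. Choose $\varrho'<\varrho$ and $\vartheta_0>0$ very small. By excision, $\mathfrak z^{\times k}$ is represented by a chain $\mathfrak b$ of $k$-tuples of distinct points of $\Gamma_t$, with boundary in $\Delta_{\varrho'}$. For small $\varsigma$, the product $\mathfrak a\times\mathfrak b\times[\vartheta_0,T]$ defines a chain $\mathfrak c$ in $\mathcal M$.

By \eqref{upper}, $\widetilde F\le c_*+\kappa_1\eta$ on $\mathfrak c$, and $\widetilde F<c_*+2\delta$ on $\partial\mathfrak c$. For the part $\partial\mathfrak b$ we use that $\mathsf m(\xi)\to0$ when two points collide.

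We have $I<\iota$ for $\vartheta=\vartheta_0$, and $I>\iota$ for $\vartheta=T$ and $\xi\notin\Delta_\varrho$. A linear homotopy in the last coordinate shows that $\Pi_*[\mathfrak c]$ is the cross product of $[\mathfrak a]$, $\mathfrak z^{\times k}$ and the generator of $H_1(\R,\R\setminus\{\iota\})$. By the K\"unneth formula, it is not zero.

\emph{Step 4: Deformation.} For fixed $k$ the function $F$ is bounded, so $\{c_*+\delta\le\widetilde F\le c_*+\kappa_1\eta\}$ is compact. Suppose that this set contains no critical point.

Take the field $-\nabla\widetilde F$. Whenever its component along $\mu_i$ or $d_i$ points towards the constraint $\mu_i=\varsigma$ or $d_i=\tau$, multiply that component by the distance to the constraint. Cut the field off near the level $c_*+\delta$. The resulting flow preserves the constraints, and it decreases $\widetilde F$ at a uniform rate while $\widetilde F\ge c_*+2\delta$.

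Moving $y$ from $\cN_1$ to $\partial\cN$ would decrease $\widetilde F$ by a fixed amount, which exceeds $\kappa_1\eta$ when $\eta$ is small. So the flow deforms $\mathfrak c$ into $\{\widetilde F<c_*+2\delta\}$ within $\{y\in\cN\}$. This contradicts Step 3.
\end{proof}

\begin{proof}[Proof of Theorem \ref{crown}]
Fix a small $\eta$ and take the critical points of Proposition \ref{linking} along a sequence $\varsigma\to0$. Let $\mathcal J$ be the set of indices for which $\mu_i$ stays bounded away from zero, after passing to a subsequence. By Proposition \ref{apriori}, $\delta\le F-c_*\lesssim\sum_ia_i$. So $\mathcal J\ne\emptyset$.

For $i\in\mathcal J$, the derivatives of $F$ in $\mu_i$ and $\xi_i$ eventually vanish. By \eqref{derivatives} and the choice of $\psi$, they are obtained from $\lambda_i$ by an invertible matrix. So $\lambda_i=0$, and also $\lambda_0=0$. For $i\notin\mathcal J$, the functions $\psi_i$ and $w_i$ tend weakly to zero.

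Hence $u$ converges weakly to a solution $u_\eta$ of \eqref{P}. As $\eta\to0$,
\[
\Big|u_\eta-v(y)+\sum_{i\in\mathcal J}w_i\Big|\le o(1)\Big(v(y)+\sum_{i\in\mathcal J}w_i\Big),\qquad I\le\eta,\qquad\nabla\varphi(y)\to0 .
\]
Lemma \ref{many} gives $|\mathcal J|\to\infty$. The balls $B_i$ are disjoint, so $J(u_\eta)=\frac sN\int|u_\eta|^{p+1}\gtrsim|\mathcal J|\to\infty$. Since $\int w_i\lesssim a_i$, a subsequence of $u_\eta$ converges in $L^1$ to an element of $\cK$. Finally $u_\eta(\xi_i)<0$ for $i\in\mathcal J$, so $u_\eta$ changes sign.
\end{proof}

\section{Existence of essential sets and proof of the main results}\label{sec6}

\begin{prop}\label{essential}
If \textnormal{(T)} holds, then there is an essential set.
\end{prop}

\begin{proof}
Consider a compact interval in $(0,\infty)\setminus S\N$. By Theorem \ref{known}(a) and Corollary \ref{compact}, the positive solutions with energy in this interval form a compact set. By \eqref{loj}, they have finitely many energies. Since the sublevel sets are open, we may lower $c'$ and $c''$ in (T) slightly and assume that they are regular values.

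The functionals
\[
J_\eps(u):=\frac12\|u\|^2-\int_\Omega\frac{u_+^{p+1-\eps}-1}{p+1-\eps}-\frac{|\Omega|}{p+1}
\]
satisfy the Palais--Smale condition and decrease to $J_+$ as $\eps\downarrow0$. So $J^c$ is the increasing union of the open sets $\{J_\eps<c\}$. By Theorem \ref{known}(b), the critical points of $J_\eps$ with values in the interval accumulate only at critical points of $J_+$. Therefore
\begin{equation}\label{regular}
H_*(J^{b''},J^{b'})=0\quad\text{if }[b',b'']\subset(0,\infty)\setminus S\N\text{ contains no critical value of }J_+.
\end{equation}
Hence there are a critical value $c_0$ and $t_1>0$ such that the groups $H_*(J^{c_0+t},J^{c_0-t'})$, for $0<t,t'\le t_1$, are nonzero and isomorphic through the inclusions. Let $\cK$ be the set of positive solutions with energy $c_0$. Choose $\cN$ so small that $\varphi<c_0+t_1$ on it.

Given $\cN_1$, let $\cU$ be the open $r$-neighborhood of $\cK$ in $D$. Take $r$ so small that $P\cU\subset\cN_1$ and that Lemma \ref{background}(a) holds in $\cU$. We claim that, if $r$ is small, then $\|J_\eps'\|\ge c_r>0$ on $\{r/2\le\dist(\cdot,\cK)\le r\}$ for all small $\eps$. Otherwise there is a sequence $u_n$ in this set with $\eps_n\to0$ and $J'_{\eps_n}(u_n)\to0$. It converges weakly to some $u\in\cK$, and
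\[
\|u_n-u\|^2\le C\|u_n-u\|^{p+1}+o(1),\qquad\|u_n-u\|\le2r+o(1).
\]
This forces strong convergence, a contradiction.

Take $t_0\le t_1$ much smaller than $rc_r$, and let $\delta<t_0$. A nonzero class in $H_*(J^{c_0+\delta},J^{c_0-t_0})$ comes from the corresponding pair for some $J_\eps$ with $\eps$ small. A pseudo-gradient flow of $J_\eps$ moves it into $\{J_\eps<c_0-t_0\}\cup\cU$. By excision, it comes from a class in $H_*(\cU\cap J^{c_0+\delta},\cU\cap J^{c_0-t_0})$.

Apply $P$ to this class. By Lemma \ref{background}(a), we get a class in the source of the map in (E) whose image under $v$ is nonzero in $H_*(J^{c_0+t_1},J^{c_0-\delta})$. This proves (E).
\end{proof}

For $u_+\ne0$ let
\[
Q(u):=\max_{t\ge0}J_+(tu)=\frac sN\big(\|u\|/|u_+|_{p+1}\big)^{N/s}.
\]
We identify positive multiples of $u$ and write $Q^c:=\{Q<c\}$. The homotopy type of $J^c$ minus the Nehari manifold does not depend on $c>0$, and the Nehari manifold has codimension one. So $J^{c'}\subset J^{c''}$ is a homology equivalence if and only if $Q^{c'}\subset Q^{c''}$ is one.

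The next proof follows the scheme of Bahri and Coron \cite{BC}, including their use of Jensen's inequality. The difference is that we must allow positive solutions to exist.

\begin{prop}\label{bc}
Let $H_m(\Omega)\ne0$ for some $m\ge1$. Assume that, for each $j\in\N$, the set $\cK_j$ of positive solutions with energy $jS$ is compact. Then \textnormal{(T)} holds.
\end{prop}

\begin{proof}
By Thom's theorem, there are a closed connected $m$-manifold $M$, a map $M\to\Omega$ and a class $\omega\in H^m(\overline\Omega)$ whose pullback to $M$ is nonzero. We do not distinguish the points of $M$ from their images. Let $\cB_k$ be the space of probability measures on $M$ with at most $k$ atoms and no other mass, and let $\cB_0:=\emptyset$. Let $\mathfrak w_k\in H_*(\cB_k,\cB_{k-1})$ be the fundamental class.

The symmetric product $SP^k(\overline\Omega)$ carries the class $o=\sum_i\omega(x_i)$. It is obtained by adding $k$ copies of a map $\overline\Omega\to K(\mathbb Z_2,m)$ representing $\omega$. Let $o_k$ be its pullback to $\cB_k\setminus\cB_{k-1}$. This class is dual to the set of measures having an atom at a fixed point, which is a cone over $\cB_{k-1}$. Hence, as in \cite{BC},
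\begin{equation}\label{cap}
\partial(o_k\frown\mathfrak w_k)=\mathfrak w_{k-1}\quad(k\ge2),\qquad o_1\frown\mathfrak w_1=[\mathrm{point}].
\end{equation}

\emph{Step 1: Test functions.} Let $g(\sum t_i\delta_{x_i}):=u=\sum t_iw_i$, where $w_i$ has center $x_i$ and a fixed small scale $\mu$. Put $V_i:=h_i/w_i$ and $\pi_i:=t_iw_i/u$. Then $\|u\|^2=\int u^2\sum\pi_iV_i$. By the inequalities of H\"older and Jensen,
\begin{equation}\label{jensen}
Q(u)\le\frac sN\int\Big(\sum\pi_iV_i\Big)^{N/2s}\le\frac sN\sum\int\pi_iV_i^{N/2s}.
\end{equation}
By \eqref{wi}, $\frac sN\int V_i^{N/2s}\le S+C\mu^\alpha$. Order the weights so that $0<t_1\le\dots\le t_k$. For small $\mu$, we have $1-\pi_i\ge c(k-i)\mu^\alpha$ on $B(x_i,\mu)$. So
\[
Q(u)\le kS+\big(Ck-ck(k-1)\big)\mu^\alpha .
\]
In particular, there is $k_0$ such that $\max_{\cB_{k_0}}Q\circ g<k_0S$ for small $\mu$.

Let $\nu(u)$ be the measure $u_+^{p+1}dx$, normalized to have mass $k$. Suppose that $Q(u)\ge kS-\eps$, with $\eps$ and $\mu$ small. Then both inequalities in \eqref{jensen} are almost equalities, and so is the bound $\pi_i\le1$ under the integral. By uniform convexity, $\nu(u)$ is close in $L^1$ to $\frac s{NS}\sum V_i^{N/2s}$. So it is weakly close to $\sum\delta_{x_i}$.

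\emph{Step 2: Extension of $o$.} By Theorem \ref{known}(a), the limits of $\nu$ along Palais--Smale sequences at level $kS$ are of two kinds. They lie in $SP^k(\overline\Omega)$, or they have a diffuse part coming from $\bigcup_{j\le k}\cK_j$. These two sets of measures are compact and disjoint.

Choose disjoint open neighborhoods of them, the first of which retracts onto the polyhedron $SP^k(\overline\Omega)$. Let $\cU$ be the preimage of their union under $\nu$. Then $o$ defines a class on $\cU$, which we take to be zero on the second part.

Let $Q^\pm:=Q^{kS\pm\eps}$ with $\eps$ small. The quantitative deformation lemma on the unit sphere gives a deformation $\Phi_t$ of $Q^+$. It does not increase $Q$, it moves points very little, and $\Phi_1(Q^+)\subset Q^-\cup(\cU\cap Q^+)$.

\emph{Step 3: Induction.} Suppose that (T) fails, and let $X_k:=Q^{(k+1/2)S}$. Then $H_*(X_k,X_{k-1})\cong H_*(Q^+,Q^-)$. Fix $\eps$, and then $\mu$, so small that the previous steps apply for all $k\le k_0$. Step 1 gives $g_*\mathfrak w_{k_0}=0$ in $H_*(X_{k_0},X_{k_0-1})$.

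Assume that $g_*\mathfrak w_k=0$, and let $g':=\Phi_1\circ g$. Then $g'_*\mathfrak w_k=0$ in $H_*(Q^-\cup(\cU\cap Q^+),Q^-)$. By excision, $o$ acts on this group by the cap product. By Step 1, $g'^*o=o_k$ near the compact set where $g'\notin Q^-$. Naturality gives $g_*(o_k\frown\mathfrak w_k)=0$ in $H_*(X_k,X_{k-1})$.

For $k\ge2$, \eqref{cap} now gives $g_*\mathfrak w_{k-1}=0$ in $H_*(X_{k-1},X_{k-2})$. For $k=1$ we find that a point is zero in $H_0(X_1,X_0)$. This is absurd, since $X_0=\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
A nondegenerate positive solution is an essential set, and (T) provides one by Proposition \ref{essential}. Now apply Theorem \ref{crown}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Part 1 follows from Proposition \ref{essential} and Theorem \ref{crown}. Part 2 is Proposition \ref{bc}. In both cases there are infinitely many solutions.

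For part 3, note that composition with a diffeomorphism $C^1$-close to the identity changes $Q$ by a factor close to $1$. Assume (T), with $c'$ and $c''$ regular. By \eqref{regular}, the map
\[
H_*(Q^{c''-\eps},Q^{c'-\eps})\to H_*(Q^{c''+\eps},Q^{c'+\eps})
\]
is nonzero for small $\eps$. It factors through the group $H_*(Q^{c''},Q^{c'})$ of every sufficiently close domain. So (T) is stable, and this argument applies to any smooth bounded domain.

Now let $\Omega_t:=\{\dist(\cdot,\Omega)<t\}$, and suppose that (T) fails for all $0<t\le t_1$. Let $c\notin S\N$. For $t<t'$ close to each other, such diffeomorphisms invert the inclusion $Q^c(\Omega_t)\subset Q^c(\Omega_{t'})$ up to homotopy and a small change of level. So this inclusion is a homology equivalence, and then the same holds for all $0<t<t'\le t_1$.

Fix such a pair $t<t'$. Repeat the proof of Proposition \ref{bc} for $\Omega_t$, but perform the deformation $\Phi$ in $\Omega_{t'}$. A Palais--Smale sequence in $\Omega_{t'}$ whose distance to $D^s_0(\Omega_t)$ tends to zero has weak limit zero, by the strong maximum principle. So only the first part of $\cU$ is needed, and no compactness assumption is used. Step 3 gives $g_*(o_k\frown\mathfrak w_k)=0$ in the pair for $\Omega_{t'}$, and hence in the pair for $\Omega_t$. We reach the same contradiction.
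\end{proof}

\begin{proof}[Proof of Corollary \ref{contractible}]
By Theorem \ref{main2}, some annulus $\Omega_0$ satisfies (T). Remove a thin tube around a radial segment joining its two boundary spheres, and round the edges. This gives smooth contractible domains $\Omega_\eps\subset\Omega_0$.

Since $N-1\ge2s$, the segment has zero capacity. So the orthogonal projections onto $D^s_0(\Omega_\eps)$ converge to the identity of $D^s_0(\Omega_0)$, uniformly on compact sets. Thus a nontrivial relative cycle in $(J^{c''},J^{c'})$ is homotopic to one in $D^s_0(\Omega_\eps)$, and $\Omega_\eps$ satisfies (T) for small $\eps$. The same holds for all $C^1$-close domains, by the previous proof. Theorem \ref{main1} applies to them.
\end{proof}

\appendix
\section{An auxiliary lemma}

\begin{lem}\label{diagonal}
Let $Y\subset\R^N$ be a compact manifold with boundary such that $H_j(Y)=0$ for $j>m\ge1$. Let $0\ne\mathfrak z\in H_m(Y)$ and $k\ge2$. Then $\mathfrak z^{\times k}\ne0$ in $H_{km}(Y^k,\Delta_\varrho)$ for all small $\varrho$.
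\end{lem}

\begin{proof}
Let $\Delta^k\subset Y^k$ be the set where two coordinates coincide, with $\Delta^1:=\emptyset$. We claim that its \v Cech cohomology vanishes above degree $(k-1)m$.

The pair $(\Delta^k,\Delta^{k-1}\times Y)$ is relatively homeomorphic to $k-1$ disjoint copies of $(Y^{k-1},\Delta^{k-1})$. By induction, the cohomology of $\Delta^{k-1}\times Y$ vanishes above degree $(k-1)m$. That of $(Y^{k-1},\Delta^{k-1})$ vanishes above degree $\max\{(k-1)m,(k-2)m+1\}=(k-1)m$. This proves the claim.

Choose $\omega\in H^m(Y)$ with $\omega(\mathfrak z)=1$. Then $\omega^{\times k}$ vanishes on $\Delta^k$, and therefore on $\Delta_\varrho$ for small $\varrho$. So it lifts to a class in $H^{km}(Y^k,\Delta_\varrho)$, which takes the value $1$ on $\mathfrak z^{\times k}$.
\end{proof}

\end{document}
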